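\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\tu}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\SH}{\mathsf{SH}}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MU}{\mathsf{MU}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
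\newcommand{\Cell}{\mathrm{Cell}}
\newcommand{\Be}{\mathrm{Re}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Cellular classifying spaces and the Chow K\"unneth property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every complex linear algebraic group $G$ we prove that the weak Chow K\"unneth property, the Chow K\"unneth property and the mixed Tate property of $BG$ are equivalent. Totaro asked this for finite groups. We also prove that these properties force $\MU^*(BG)$ to be even and isomorphic to the algebraic cobordism of $BG$, so that Totaro's conjectural formula for the Chow ring of $BG$ holds. For finite groups we obtain a converse.

The proofs use the presentation of cellular motivic spectra by graded modules to lift the self-duality of the Morava $K$-theory of a finite group along Betti realization.
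\end{abstract}

\tableofcontents

\section{Introduction}

The classifying space $BG$ of a complex linear algebraic group is a colimit of smooth varieties, and so has a Chow ring \cite{T1}. For the classical examples this ring has two remarkable features: it satisfies the K\"unneth formula, and it can be read off from the complex cobordism of $BG$. Both features have been established group by group, usually by stratifying a representation.

To understand the first feature Totaro \cite{T3} studied three properties, with coefficients in a commutative ring $R$:
\begin{itemize}
\item $BG$ is \emph{mixed Tate} if its motive is cellular.
\item $BG$ has the \emph{Chow K\"unneth property} if
$$\CH^*(BG;R)\ot_R\CH_*(Y;R)\to\CH_*(BG\times Y;R)$$
is bijective for every separated scheme $Y$ of finite type.
\item $BG$ has the \emph{weak Chow K\"unneth property} if $\CH^*(BG;R)\to\CH^*(BG_F;R)$ is surjective for every finitely generated field $F/\bC$.
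\end{itemize}
Each property implies the next, and all three fail for some finite groups. For smooth proper varieties they are equivalent \cite[Theorem 4.1]{T3}. For open varieties they are not: the complement of a curve of genus one in the affine plane has the Chow K\"unneth property without being mixed Tate.

The varieties approximating $BG$ are open. Nevertheless Totaro asked whether for finite groups these three properties and three further ones are all equivalent \cite[Introduction and \S 9]{T3}. P\u{a}durariu \cite{Pa} took up the question and proved that groups of order $p^3$ are mixed Tate. In this article we prove the equivalence of the three properties above, and we do not need $G$ to be finite.

\begin{theorem}\label{A}(Theorem \ref{kun})
Let $G$ be a complex linear algebraic group and $R$ one of the rings $\ZZ,\ZZ_{(p)},\bF_p$. With coefficients in $R$ the following are equivalent:
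\begin{enumerate}
\item $BG$ is mixed Tate.
\item $BG$ has the Chow K\"unneth property.
\item $BG$ has the weak Chow K\"unneth property.
\item For every finite subgroup $\Gamma\subset G$ the map
$$\CH^*(B\Gamma;R)\ot_R\CH^*(BG;R)\to\CH^*(B(\Gamma\times G);R)$$
is surjective.
\end{enumerate}
If $G$ is finite, it suffices to take $\Gamma=G$ in 4.
\end{theorem}

The second feature concerns Totaro's cycle map
\begin{equation}\label{cyc}
\CH^*(BG;R)\to\MU^*(BG)\,\widehat\ot_{\MU^*}R.
\end{equation}
Totaro conjectured that it is a $p$-local isomorphism whenever $\MU^*(BG)$ is $p$-locally concentrated in even degrees. He proved that it is an isomorphism for abelian groups, symmetric groups and several series of classical groups \cite{T1}; further cases are in \cite{T2}. Yagita \cite{Ya} and Deshpande \cite{De} studied the finer map from algebraic cobordism $\Omega^*(BG)$ to $\MU^*(BG)$. These results proceed by computing both sides. We show that the second feature is a consequence of the first.

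\begin{theorem}\label{B}(Theorem \ref{cob})
Let $G$ be a complex linear algebraic group and $R=\ZZ$ or $\ZZ_{(p)}$. If $BG$ has the weak Chow K\"unneth property with coefficients in $R$, then
$$\Omega^*(BG)\,\widehat\ot\,R\to\MU^*(BG)\,\widehat\ot\,R$$
and the cycle map (\ref{cyc}) are isomorphisms. In particular their targets are concentrated in even degrees.
\end{theorem}

With finite coefficients we identify the whole bigraded algebraic cobordism of $BG$ in topological terms (Theorem \ref{fin}). For finite groups the hypothesis of Theorem \ref{B} is necessary in the following sense.

\begin{theorem}\label{C}(Theorem \ref{conv})
Let $G$ be finite. Then $BG$ is mixed Tate with coefficients in $\bF_p$ if and only if the Morava $K$-theories $K(n)^*(BG)$ at $p$ are even for all $n\geq1$ and the mod $p$ cycle map of $G\times G$ is bijective.
\end{theorem}

As applications we show that all groups of order $32$ are mixed Tate, which was asked in \cite{Pa}, and that for every prime $p$ there is a $p$-group $G$ for which $\CH^*(BG)\ot\CH^*(BG)\to\CH^*(B(G\times G))$ is not surjective (Corollaries \ref{32} and \ref{fail}).

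We do not treat the other three properties on Totaro's list, which concern birational geometry and the Grothendieck ring of varieties. Nor do we prove his conjecture on (\ref{cyc}) for groups without the weak Chow K\"unneth property.

The idea is as follows. For a smooth proper variety the analogous theorems follow by decomposing the diagonal, as in the work of Bloch--Srinivas \cite{BS} and in \cite[Theorem 4.1]{T3}. This needs an integration map, which the Chow ring of $B\Gamma$ lacks. The topological Morava $K$-theory of $B\Gamma$ does have one, by Greenlees--Sadofsky \cite{GS}, and Strickland \cite{St} showed that the transfer along the diagonal then plays the role of the diagonal class.

To transport this to algebraic geometry we follow Heine \cite{He}, who presents cellular motivic modules as modules over a graded ring and lifts structure along Betti realization where realization is an equivalence on the relevant mapping spectra. (For motivic cohomology such a presentation is also due to Spitzweck \cite{Sp}.) The presentation shows that the integration map lifts if $B\Gamma$ is cellular. In particular it lifts for symmetric groups, and by transfer it then lifts for all finite groups, cellular or not.

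Finally we let $n$ tend to infinity. This step is inspired by Ravenel--Wilson--Yagita \cite{RWY}, and by the fact that algebraic Morava $K$-theory sees Chow groups of small codimension, as in \cite{Se}.

\subsection{Overview}

In section \ref{s2} we use the graded model to lift homology classes of cellular varieties along Betti realization (Proposition \ref{lift}).

In section \ref{s3} we construct the integration class of a finite group (Proposition \ref{int}) and prove a trace formula (Proposition \ref{trace}). We deduce a vanishing theorem for groups that satisfy condition 4 of Theorem \ref{A} (Theorem \ref{van}).

In section \ref{s4} we apply the vanishing theorem twice: to the cofiber of cellular approximation, which gives Theorem \ref{A}, and to the cofiber of Betti realization, which gives Theorem \ref{B}. The appendix approximates a linear algebraic group by its finite subgroups.

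\subsection{Notation and Terminology}

\begin{itemize}
\item We work over $\bC$ and write $\SH=\SH(\bC)$. For a smooth scheme $X$ we write $X_+$ for its suspension spectrum.
\item For $F\in\SH$ let $F^{a,b}(X)=[X_+,\Sigma^{a,b}F]$ and $F_{a,b}(X)=\pi_{a,b}(F\wedge X_+)$. The \emph{Chow degree} of $F^{a,b}$ is $2b-a$, and that of $F_{a,b}$ and $\pi_{a,b}$ is $a-2b$. We put $F\{j\}=\Sigma^{2j,j}F$ and call it a twist of $F$.
\item A module over a motivic $\mathbb{E}_\infty$-ring $A$ is \emph{cellular} if it lies in the localizing subcategory generated by the objects $\Sigma^{a,b}A$.
\item The tensor product of $\MGL$-modules is written $\ot$, and $M(X)=\MGL\wedge X_+$. For homogeneous elements $y_i$ of $\pi_{*,*}\MGL$ we let $F/(y_1,y_2,\dots)$ be the tensor product of $F$ with the cofibers $\MGL/y_i$. An infinite tensor product is the colimit of the finite ones.
\item A \emph{finite extension} of some objects is an object with a finite filtration whose layers are among them.
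\item A tower $(A_N)$ of abelian groups is \emph{pro-zero} if for every $N$ some map $A_{N'}\to A_N$ is zero. A map of towers is a \emph{pro-isomorphism} if its kernel and cokernel are pro-zero.
\end{itemize}

\section{Cellular objects and Betti realization}\label{s2}

In this section we prove Proposition \ref{lift}. We fix a prime $p$ and begin with the facts about algebraic cobordism that we use throughout.

\subsection{Quotients of algebraic cobordism}

\begin{recollection}\label{rec}
Let $X$ be a smooth variety and $\Omega^b(X)=\MGL^{2b,b}(X)$.
\begin{enumerate}
\item By \cite{LM,Le1,Ho1} the ring $\Omega^*(\mathrm{Spec}\,\bC)$ is the Lazard ring $\bL=\ZZ[x_1,x_2,\dots]$, where $x_i\in\pi_{2i,i}\MGL$ is said to have weight $i$. We have $\Omega^*(X)\ot_\bL\ZZ=\CH^*(X)$, and $\Omega^b(X)=0$ for $b>\dim X$. Moreover $\MGL^{a,b}(X)=0$ for $a>2b$.
\item By \cite{Ho1} the quotient $H=\MGL/(p,x_1,x_2,\dots)$ represents mod $p$ motivic cohomology. We have $H^{a,b}(X)=0$ if $b<0$ or $a>2b$, and $\pi_{*,*}H=\bF_p[\tau]$ with $\tau\in\pi_{0,-1}$.
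\item The spectrum $\MGL\{j\}$ is $j$-connective in the homotopy $t$-structure. If $F$ is $s$-connective, then $F_{a,b}(X)=0$ for $s>a-b$ and $F^{a,b}(X)=0$ for $s>b-a+\dim X$ \cite{Mo,Ho1}.
\item The compact objects of $\SH$ are the dualizable ones. They form the thick subcategory generated by the twists of $S_+$, for $S$ smooth and projective \cite{Ri}. Hence the twists of the duals $S_+^\vee$ generate them as well.
\item Betti realization $\Be:\SH\to\mathrm{Sp}$ is a symmetric monoidal left adjoint. It sends $\MGL$ to $\MU$, $x_i$ to $x_i$ and $\tau$ to a unit.
\end{enumerate}
\end{recollection}

\begin{notation}
Let $\Be_*$ be the right adjoint of $\Be$ and $D$ the cofiber of the unit $\tu\to\Be_*\Be\,\tu$. By Recollection \ref{rec} 4.\ the functor $\Be_*$ preserves colimits and satisfies the projection formula. So $F\wedge D$ is the cofiber of $F\to\Be_*\Be\,F$, and there is a long exact sequence
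\begin{equation}\label{les}
(F\wedge D)^{a-1,b}(X)\to F^{a,b}(X)\to(\Be\,F)^a(X(\bC))\to(F\wedge D)^{a,b}(X).
\end{equation}
There is a similar one in homology.
\end{notation}

\begin{notation}
For $n\geq1$ we put
$$e=p^n-1,\qquad v=x_e,\qquad k=\MGL/(p,x_i:i\neq e),\qquad K=k[v^{-1}].$$
Thus $k/v=H$. We choose the generators $x_i$ as usual, so that $\Be\,K$ is the Morava $K$-theory $K(n)$. We will not use a ring structure on $K$.

For $s\geq0$ let $\mC_s$ be the smallest class of $\MGL$-modules that is closed under colimits and extensions and contains $\MGL\{j\}$ for all $j\geq s$.
\end{notation}

\begin{lemma}\label{conn}
Let $X$ be a smooth variety.
\begin{enumerate}
\item If $F\in\mC_0$ and $y_1,y_2,\ldots\in\bL$ have weight at least $s$, then $F/(y_1,y_2,\dots)$ lies in $\mC_0$ and the fiber of $F\to F/(y_1,y_2,\dots)$ lies in $\mC_s$.
\item If $F=\MGL/(y_1,y_2,\dots)$ with $y_i\in\bL$, then $\Omega^b(X)\to F^{2b,b}(X)$ is surjective.
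\item For given $a,b$ there is an $s$ such that $(F\wedge D)^{a,b}(X)$ and $(F\wedge D)_{a,b}(X)$ vanish for all $F\in\mC_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. If $y$ has weight $j$, the fiber of $F\to F/y$ is $F\{j\}\in\mC_j$. The fiber of a composite is an extension of the fibers, and fibers commute with colimits.

2. The modules $F'$ with $F'^{\,a,b}(X)=0$ for all $a>2b$ are closed under colimits and extensions. So they include $\mC_0$, and in particular the fiber of $\MGL\to F$.

3. An object of $\mC_s$ is $s$-connective and has $2s$-connective realization. Now use Recollection \ref{rec} 3.\ and (\ref{les}).
\end{proof}

\begin{lemma}\label{nak}
Let $X,Y$ be smooth varieties.
\begin{enumerate}
\item Every element of $\Omega^*(X)$ that vanishes at some closed point is nilpotent.
\item If $\CH^*(X)\ot\CH^*(Y)\to\CH^*(X\times Y)/p$ is surjective, then so is $\Omega^*(X)\ot\Omega^*(Y)\to\Omega^*(X\times Y)/p$.
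\end{enumerate}
\end{lemma}

\begin{proof}
A graded $\bL$-module $P$ that vanishes in large cohomological degrees and satisfies $P\ot_\bL\ZZ=0$ is zero. Applied to the cokernel this gives 2. It also gives $\Omega^*(X)=\bL\cdot1+\bL\cdot\Omega^{>0}(X)$. The second summand vanishes at every closed point, so it is the kernel of restriction to any closed point. Its $(\dim X+1)$-st power is zero.
\end{proof}

\subsection{Homology classes lift along Betti realization}

\begin{recollection}\label{model}
By \cite[Theorem 1.1]{He} the cellular $H$-modules are equivalent to modules over an $\mathbb{E}_1$-algebra $\Theta$ in graded spectra. Under this equivalence $\pi_{a,b}$ becomes $\pi_a$ of the component of degree $b$. Hence $\Theta$ is the discrete graded ring $\bF_p[\tau]$, and cellular $H$-modules form the derived category of graded $\bF_p[\tau]$-modules. As $\bF_p[\tau]$ is a graded principal ideal domain, we obtain:
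\begin{enumerate}
\item Every cellular $H$-module is the sum of its shifted homology modules, and graded submodules of free modules are free.
\item Every compact cellular $H$-module is a finite sum of modules $\Sigma^{a,b}H$ and $\Sigma^{a,b}H/\tau^r$ with $r\geq1$.
\end{enumerate}
\end{recollection}

\begin{proposition}\label{lift}
Let $X$ be a smooth variety such that $H\wedge X_+$ is cellular. Let $F$ be $K$ or $\MGL/(p,x_i:i\in I)$ for any set $I$. Then $(F\wedge D)_{a,b}(X)=0$ for $a-2b\geq-1$. In particular
$$F_{a,b}(X)\to(\Be\,F)_a(X(\bC))$$
is bijective for $a-2b\geq-1$.
\end{proposition}

\begin{proof}
First let $F=H$. It suffices to check on each summand of Recollection \ref{model} 2.\ that realization is surjective on homotopy groups of Chow degree $\geq-1$ and injective on those of Chow degree $\geq-2$.

A summand $\Sigma^{a,b}H$ gives a nonzero class in $H^{a,b}(X)$, so $a\leq2b$. On this summand realization is injective. It fails to be surjective only in the bidegrees $(a,b')$ with $b'>b$, and these have Chow degree $\leq-2$.

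A summand $\Sigma^{a,b}H/\tau^r$ has a nonzero map to $\Sigma^{a+1,b-r}H$, so $a+1\leq2(b-r)$. Its realization is zero. Its homotopy groups lie in the bidegrees $(a,b-j)$ with $0\leq j<r$, and these have Chow degree $\leq-3$.

This proves the vanishing for $H$, and so for finite extensions of twists of $H$. Now let $F=\MGL/(p,x_i:i\in I)$. Let $F_s$ be the quotient of $F$ by the elements $x_i^s$ with $i\notin I$, $i\leq s$ and the elements $x_i$ with $i\notin I$, $i>s$. Then $F_s$ is a finite extension of twists of $H$, and the fiber of $F\to F_s$ lies in $\mC_s$. For fixed $a,b$ we take $s$ large and apply Lemma \ref{conn} 3. Finally, $K$ is a filtered colimit of twists of $k$.
\end{proof}

The next definition replaces the notion of a module over $K$.

\begin{definition}
A \emph{Morava module} of height $n$ is an $\MGL$-module on which $v$ acts by an equivalence, while $p$ and all $x_i$ with $i\neq e$ act by null maps.
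\end{definition}

\begin{lemma}\label{mor}
\begin{enumerate}
\item For every $C\in\SH$ the modules $K\wedge C$ and $(\lim_j(k/v^j\wedge C))[v^{-1}]$ are Morava modules.
\item Let $A$ be a Morava module and $J$ a finite tensor product of modules $\MGL/p$ and $\MGL/x_i$ with $i\neq e$, repetitions allowed. Then $A\to J\ot A$ has an $\MGL$-linear retraction.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ acts on $A$ by a null map, then $A\to A/x$ has a retraction. Retractions are preserved by tensoring, so 2.\ follows by induction on the number of factors.

For 1.\ let either $x=p$ and $P=\MGL/p$, or $x=x_i$ and $P=\MGL/(p,x_i)$. Let $w$ be the weight of $x$. The composite
\begin{equation}\label{null}
(\MGL/x)\{w\}\xrightarrow{x}\MGL/x\to P
\end{equation}
vanishes on the bottom cell, so it factors through an element of $\pi_{4w+1,2w}P$. By Proposition \ref{lift} for a point this group is $\pi_{4w+1}\Be\,P=0$.

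Thus $p$ is null on $\MGL/p$, and hence on $P=\MGL/(p,x_i)$. Tensoring (\ref{null}) with $\MGL/p$ shows that $P\{i\}\xrightarrow{x_i}P\to P/p$ is null. The second map has a retraction, so $x_i$ is null on $P$. It follows that $p$ and the $x_i$ with $i\neq e$ are null on $k$. Both modules in 1.\ are obtained from $k$ by a functor that commutes with twists and with multiplication by elements of $\bL$.
\end{proof}

\section{A trace formula for classifying spaces}\label{s3}

In this section we prove Theorem \ref{van}. We deduce it from the trace formula of Proposition \ref{trace}, which rests on the class constructed in Proposition \ref{int}.

\begin{notation}\label{UN}
Let $G\subset\GL_m$ be a closed subgroup. For $N\geq m$ let $E_N$ be the variety of injective linear maps $\bC^m\to\bC^N$. Its complement in the space of all linear maps has codimension $N-m+1$. The quotient $U_N=E_N/G$ is a smooth quasi-projective variety. We have $U_m=\GL_m/G$ and $BG=\colim_NU_N$.

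The restriction $\CH^b(BG)\to\CH^b(U_N)$ is surjective, and it is bijective for $N\geq m+b$. The same holds over extension fields, and there is a corresponding statement for products \cite{T1}.
\end{notation}

\begin{recollection}\label{tot}
Modules over the motivic cohomology spectrum $HR$ form Voevodsky's category of motives with coefficients in $R$ \cite{RO}, and the cellular modules are the mixed Tate motives. We use three results of Totaro.
\begin{enumerate}
\item $BG$ is mixed Tate if and only if $HR\wedge(\GL_m/G)_+$ is cellular \cite[Corollary 8.13]{T3}. Totaro uses compactly supported motives, which makes no difference by duality; see \cite[\S 5]{Pa}.
\item Classifying spaces of symmetric groups are mixed Tate \cite[\S 9]{T3}.
\item The Chow groups of a mixed Tate variety are finitely generated $R$-modules \cite[Theorem 3.1]{T4}.
\end{enumerate}
The map from $U_N$ to the Grassmannian of $m$-planes in $\bC^N$ is a trivial bundle with fiber $\GL_m/G$ over each Schubert cell. So if $BG$ is mixed Tate, the Gysin triangles show that every $HR\wedge U_{N+}$ is cellular.
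\end{recollection}

\begin{recollection}
A finite \'etale map $q:X'\to X$ of smooth schemes has a transfer $q^!:X_+\to X'_+$, which comes from the equivalence $q_\sharp\simeq q_*$ \cite[Theorem 6.9]{Ho2}. Transfers are compatible with composition, base change and products, and they realize to the topological transfers. We write $q_*$ for the induced map on cohomology. For every $\MGL$-module $A$ and $z\in A^{*,*}(X)$ we have $q_*q^*z=q_*(1)\cdot z$, where $q_*(1)\in\Omega^0(X)$.

Let $J,A$ be $\MGL$-modules. A class $y\in J_{*,*}(Z)$ is a map from a shift of $\MGL$ to $J\ot M(Z)$. Composition with it gives the slant product
$$A^{*,*}(Z\times X)\to(J\ot A)^{*,*}(X),\qquad w\mapsto w/y.$$
This is natural in $X$ and commutes with multiplication by classes on $X$. If $X$ is a point we write $\langle w,y\rangle$.
\end{recollection}

\begin{notation}
For a finite subgroup $\Gamma\subset\GL_m$ we write $X_N=E_N/\Gamma$. We let $t\in\Omega^0(X_N)$ be the transfer of $1$ along $E_N\to X_N$, and use the same letter for any other torsor under a finite group. We put $J_r=\MGL/(p,x_i:i\leq r,\ i\neq e)$ and write $\iota$ for the canonical maps $A\to J_r\ot A$.
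\end{notation}

\begin{proposition}\label{int}
For every finite subgroup $\Gamma\subset\GL_m$ and every $n\geq1$ there are $L,r,j$ and a class $y\in(J_r)_{2je,je}(X_L)$ such that $\langle t,y\rangle=\iota(v^j)$.
\end{proposition}

\begin{proof}
Embed $\Gamma$ in a symmetric group $W$. Choose a faithful representation of $W$ and let $E'_N\to Z_N=E'_N/W$ be the torsors of Notation \ref{UN}.

By \cite{GS} the Tate construction of $K(n)$ with trivial $W$-action vanishes, so the norm $K(n)_{hW}\to K(n)^{hW}$ is an equivalence. Its composite with the split surjection $K(n)^{hW}\to K(n)$ is the transfer. Hence for some $N$ there is a class in $K(n)_0(Z_N(\bC))$ that pairs to $1$ with the realization of $t$.

By Recollection \ref{tot} the module $H\wedge Z_{N+}$ is cellular. So by Proposition \ref{lift} this class lifts to $y_0\in K_{0,0}(Z_N)$. The same proposition for a point gives $\langle t,y_0\rangle=1$. Let $y_1\in K_{0,0}(E'_N/\Gamma)$ be the transfer of $y_0$. As transfers compose, $\langle t,y_1\rangle=1$.

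By Jouanolou's device there is an affine space bundle $Z\to E'_N/\Gamma$ with $Z$ affine, and we regard $y_1$ as a class on $Z$. The rank $m$ vector bundle associated with the $\Gamma$-torsor over $Z$ is a subbundle of a trivial bundle of some rank $L$. So the torsor is pulled back along a map $Z\to X_L$. The image $y_2\in K_{0,0}(X_L)$ of $y_1$ satisfies $\langle t,y_2\rangle=1$.

Finally $K=\colim_rJ_r[v^{-1}]$. By compactness of the sphere, both $y_2$ and this equation come from a finite stage of the colimit.
\end{proof}

For a cohomology class $z$ on $X_{N'}$ or $U_{N'}$ and $N\leq N'$, we write $z_N$ for its restriction to the $N$-th stage.

\begin{proposition}\label{trace}
Let $\Gamma,L,r,y$ be as in Proposition \ref{int} and let $N\geq m$. There are $i\geq0$ and a homogeneous class $\varepsilon\in\Omega^*(X_L\times X_N)$ such that for every $\MGL$-module $A$ and every $z\in A^{*,*}(X_{L+N})$
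$$\iota(v^iz_N)=(\varepsilon\cdot\pr_1^*z_L)/y\quad\text{in }(J_r\ot A)^{*,*}(X_N).$$
\end{proposition}

\begin{proof}
Consider the finite \'etale map $q:(E_L\times E_N)/\Gamma\to X_L\times X_N$ and put $\delta=q_*(1)$.

The two maps $(E_L\times E_N)/\Gamma\to X_{L+N}$ that send $[\phi,\psi]$ to $[(\phi,0)]$ and to $[(\psi,0)]$ are $\mathbb{A}^1$-homotopic. Indeed, $((1-\lambda)\phi,\lambda\psi)$ joins $(\phi,0)$ to $(0,\psi)$, and a fixed product of elementary matrices carries $(0,\psi)$ to $(\psi,0)$. Thus $q^*\pr_1^*z_L=q^*\pr_2^*z_N$, and applying $q_*$ gives
\begin{equation}\label{frob}
\delta\cdot\pr_1^*z_L=\delta\cdot\pr_2^*z_N.
\end{equation}

By Lemma \ref{conn} 2.\ we have $\delta/y=\iota(u)$ for some $u\in\Omega^{-je}(X_N)$. Let $x\in X_N$ be a closed point. Over $X_L\times\{x\}$ the covering $q$ is $E_L\to X_L$, so
$$\iota(u|_x)=\langle t,y\rangle=\iota(v^j).$$
Replacing $u$ by $u-u|_x+v^j$ we may assume that $u|_x=v^j$. Then $u-v^j$ is nilpotent by Lemma \ref{nak}. Hence $u'u=v^i$ for some $i$ and some homogeneous $u'\in\Omega^*(X_N)$. We put $\varepsilon=\delta\cdot\pr_2^*u'$. By (\ref{frob})
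$$(\varepsilon\cdot\pr_1^*z_L)/y=(\delta\cdot\pr_2^*(u'z_N))/y=\iota(uu'z_N)=\iota(v^iz_N).$$
\end{proof}

So far $\Gamma$ was arbitrary. We now impose the K\"unneth condition.

\begin{definition}
A linear algebraic group $G$ is \emph{$p$-decomposable} if
$$\CH^*(B\Gamma)\ot\CH^*(BG)\to\CH^*(B(\Gamma\times G))/p$$
is surjective for every finite subgroup $\Gamma\subset G$. If $G$ is finite, we require this only for $\Gamma=G$.
\end{definition}

\begin{theorem}\label{van}
Let $G$ be $p$-decomposable, $c\in\ZZ$, and $A$ a Morava module of any height whose homotopy groups vanish in Chow degree $c$. Then the tower $A^{a,b}(U_N)$ is pro-zero whenever $2b-a=c$.
\end{theorem}

\begin{proof}
Fix $N$. By Lemma \ref{approx} there are a finite subgroup $\Gamma\subset G$ and a map of $\MGL$-modules $\sigma:M(U_N)\to M(X_N)/p$ that lifts the reduction map $M(U_N)\to M(U_N)/p$. If $G$ is finite we take $\Gamma=G$. For a module $F$ and a smooth variety $Z$, composition with $\sigma$ gives a map
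$$\sigma^*:F^{*,*}(Z\times X_N)\to(F/p)^{*,*}(Z\times U_N).$$
On classes pulled back from $Z\times U_N$ it is reduction mod $p$. Since $\sigma$ acts on the second factor only, $\sigma^*$ commutes with slant products along $Z$ and with multiplication by classes on $Z$.

Choose $L,r,y,i,\varepsilon$ as in Proposition \ref{trace}. By hypothesis and Notation \ref{UN}, the group $\CH^*(X_L\times U_N)/p$ is spanned by external products. By Lemma \ref{conn} 2.\ and Lemma \ref{nak} 2., the class $\sigma^*\varepsilon$ is therefore the reduction of a finite sum $\sum_\nu\alpha_\nu\times\beta_\nu$, with homogeneous $\alpha_\nu\in\Omega^*(X_L)$ and $\beta_\nu\in\Omega^*(U_N)$.

Let $z\in A^{a,b}(U_{L+N})$ and let $z'$ be its pullback to $X_{L+N}$. We apply $\sigma^*$ to the trace formula for $z'$ and obtain
$$\iota(v^iz_N)=\sum_\nu\beta_\nu\cdot\langle\alpha_\nu z'_L,y\rangle\quad\text{in }((J_r\ot A)/p)^{*,*}(U_N).$$
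By Lemma \ref{mor} the map $A\to(J_r\ot A)/p$ has a retraction $\rho$. So
$$v^iz_N=\sum_\nu\beta_\nu\cdot\rho\langle\alpha_\nu z'_L,y\rangle\quad\text{in }A^{*,*}(U_N).$$
The classes $\alpha_\nu$ and $y$ have Chow degree $0$. Hence $\rho\langle\alpha_\nu z'_L,y\rangle\in\pi_{*,*}A$ has Chow degree $c$ and vanishes. As $v$ is invertible on $A$, we get $z_N=0$.
\end{proof}

\section{A model for cellular classifying spaces}\label{s4}

In this section we deduce the theorems of the introduction from Theorem \ref{van}. In both applications we first fix a bidegree and then choose the height.

\subsection{The K\"unneth formula implies cellularity}

\begin{notation}
Let $\Cell$ be the right adjoint to the inclusion of cellular spectra into $\SH$, and let $C(F)$ be the cofiber of $\Cell(F)\to F$. The functor $C$ is exact and commutes with twists.

We have $\pi_{*,*}C(F)=0$, and hence $\pi_{*,*}(A\wedge C(F))=0$ for every cellular spectrum $A$. This applies to $HR$ and to the quotients of $\MGL$ \cite{Ho1}. It follows that $HR\wedge F$ is cellular if and only if $HR\wedge C(F)=0$.
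\end{notation}

The next lemma is our second use of the graded model.

\begin{lemma}\label{bound}
Let $S$ be a smooth projective variety and $h=H\wedge C(S_+^\vee)$. For every smooth scheme $X$ we have $h^{a,b}(X)=0$ if $b<0$ or $a>2b$.
\end{lemma}

\begin{proof}
This vanishing property is preserved by sums and cofibers. It holds for $H\wedge S_+^\vee$, whose value on $X$ is $H^{*,*}(X\times S)$. It also holds for $\Sigma^{a',b'}H$ if $(a',b')$ lies in the region $b'\leq0$, $a'\geq2b'$.

The cellular $H$-module $H\wedge\Cell(S_+^\vee)$ has homotopy groups $H^{-*,-*}(S)$, and these lie in that region. The region is stable under multiplication by $\tau$. So by Recollection \ref{model} 1.\ this module is the cofiber of a map between sums of modules $\Sigma^{a',b'}H$ with $(a',b')$ in the region. Thus it has the vanishing property, and so does $h$.
\end{proof}

\begin{proposition}\label{cellp}
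If $G\subset\GL_m$ is $p$-decomposable, then $H\wedge(\GL_m/G)_+$ is cellular.
\end{proposition}

\begin{proof}
Let $S$ be smooth and projective, $C=C(S_+^\vee)$ and $h=H\wedge C$. By Lemma \ref{bound} and the Gysin sequences of a smooth stratification, removing a closed subset of codimension $>b$ from a smooth variety does not change $h^{*,b}$. The variety $U_{N+1}$ contains a vector bundle over $U_N$ as an open subset, with complement of codimension at least $N-m+1$. Hence
\begin{equation}\label{stab}
h^{*,b}(BG)=h^{*,b}(U_N)\quad\text{for }N\geq m+b.
\end{equation}

We first prove that $h^{*,*}(BG)=0$. If not, by Lemma \ref{bound} there is a nonzero class $z\in h^{a,b}(BG)$ of least Chow degree. Choose $n$ with $e>b$ and put $\hat k=\lim_j(k/v^j\wedge C)$. The obstructions to lifting $z$ through this tower lie in the groups $h^{a+1+2je,\,b+je}(BG)$. These have smaller Chow degree and so vanish. Thus $z$ lifts to a class $\hat z\in\hat k^{a,b}(BG)$.

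All homotopy groups of $k/v^j\wedge C$ vanish. Hence so do those of $\hat k$ and of the Morava module $\hat k[v^{-1}]$. By Theorem \ref{van} the restriction $\hat z_N$ maps to zero in $\hat k[v^{-1}]^{a,b}(U_N)$ for every $N$. As $U_{N+}$ is compact, $\hat z_N$ is killed by a power of $v$.

On the other hand there is a cofiber sequence $\hat k\{e\}\xrightarrow{v}\hat k\to h$. So the kernel of $v$ on $\hat k^{*,b'}(U_N)$ is a quotient of $h^{*,b'-e}(U_N)$, which is zero for all $b'\leq b$. Therefore $\hat z_N=0$ for all $N$. By (\ref{stab}) we get $z=0$, a contradiction.

Next we prove that $h^{*,*}(U_m)=0$. Fix $b\geq0$, take $N\geq m+b$ and put $Y=(E_N\times\GL_m)/G$. This is an open subset of a vector bundle over $U_m$ with complement of codimension $>b$. So $h^{*,b}(U_m)=h^{*,b}(Y)$.

The map $Y\to U_N$ is a $\GL_m$-torsor, and so is a composite of projective bundles, affine space bundles and $\bG_m$-torsors. The property that $h^{*,b'}$ vanishes for all $b'\leq b$ passes from the base to the total space of each of these, by the projective bundle formula, homotopy invariance and the Gysin sequence. It holds for $U_N$ by (\ref{stab}), and so it holds for $Y$.

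We have shown that $(H\wedge C(F))^{*,*}(U_m)=0$ for $F=S_+^\vee$. By Recollection \ref{rec} 4.\ the same holds for every compact $F$, and we take $F=U_{m+}$. Then the map of $H$-modules $H\wedge F\to H\wedge C(F)$ is null. So $H\wedge F$ is a retract of the cellular module $H\wedge\Cell(F)$.
\end{proof}

\begin{theorem}\label{kun}
Let $G$ be a complex linear algebraic group and $R$ one of $\ZZ,\ZZ_{(p)},\bF_p$. Conditions 1--4 of Theorem \ref{A} are equivalent. They hold if and only if $G$ is $p$-decomposable for every prime $p$ that is not invertible in $R$.
\end{theorem}

\begin{proof}
The implications $1\Rightarrow2\Rightarrow3$ are proved in \cite{T3}.

The implication $3\Rightarrow4$ is standard. Under 3.\ the group $\CH_*(Z\times U_N;R)$ is spanned by external products for every scheme $Z$ of finite type. Indeed, we may assume that $Z$ is integral. A class on $Z\times U_N$ then agrees over the generic point of $Z$ with some $[Z]\times\beta$. The difference comes from $Z'\times U_N$ with $\dim Z'<\dim Z$, and we conclude by induction. Taking $Z=X_N$ for large $N$ gives 4.

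Condition 4.\ implies $p$-decomposability for every prime $p$ that is not invertible in $R$. Assume the latter and put $F=(\GL_m/G)_+$. By Proposition \ref{cellp} we have $H\bF_p\wedge C(F)=0$ for these primes. This proves 1.\ for $R=\bF_p$. For the other two rings it shows that $HR\wedge C(F)=H\bQ\wedge C(F)$.

It remains to see that $H\bQ\wedge F$ is cellular. By Lemma \ref{norm} and a transfer along a finite covering, it is a retract of $H\bQ\wedge(\GL_m/T)_+$ for a torus $T$. We may assume that $T$ consists of diagonal matrices. Then $\GL_m/T$ is obtained from the flag variety by affine space bundles and $\bG_m$-torsors, so its motive is cellular.
\end{proof}

\begin{corollary}\label{32}
For every group $G$ of order $32$ the classifying space $BG$ over $\bC$ is mixed Tate.
\end{corollary}

\begin{proof}
It has the weak Chow K\"unneth property by \cite[\S 10]{T3}.
\end{proof}

\subsection{Algebraic cobordism is topological}

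From now on the topological cohomology of a variety means that of its complex points.

\begin{theorem}\label{fin}
Let $G$ be $p$-decomposable and $a\leq2b+1$. For every $n\geq1$ and every power $\ell$ of $p$ the maps of towers
$$K^{a,b}(U_N)\to K(n)^a(U_N),\qquad(\MGL/\ell)^{a,b}(U_N)\to(\MU/\ell)^a(U_N)$$
are pro-isomorphisms. Consequently $K(n)^*(BG)$ is even, and
$$(\MGL/\ell)^{a,b}(BG)\cong(\MU/\ell)^a(BG).$$
\end{theorem}

\begin{proof}
Call a module $F$ \emph{topological} if the tower $(F\wedge D)^{a,b}(U_N)$ is pro-zero whenever $a\leq2b+1$. This property is preserved by twists and extensions. By (\ref{les}) the first assertion follows if $K$ and $\MGL/p$ are topological.

By Proposition \ref{lift} for a point, the homotopy groups of the Morava module $K\wedge D$ vanish in Chow degrees $\geq-1$. So $K$ is topological for every $n$, by Theorem \ref{van}.

To treat $\MGL/p$ we fix $N,a,b$. Choose $s\geq1$ as in Lemma \ref{conn} 3.\ for $X=U_N$. Then choose $n$ such that $e>s^3+|a|+|b|$, and put
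$$Q=\MGL/(p,\ x_1^s,\dots,x_s^s,\ x_i:i>s,\ i\neq e).$$
This is a finite extension of modules $k\{j\}$ with $0\leq j\leq s^3$. In particular $Q[v^{-1}]$ is topological. We claim that both maps
\begin{equation}\label{inj}
(\MGL/p\wedge D)^{a,b}(U_N)\to(Q\wedge D)^{a,b}(U_N)\to(Q[v^{-1}]\wedge D)^{a,b}(U_N)
\end{equation}
are injective.

For the first map this holds because the fiber of $\MGL/p\to Q$ lies in $\mC_s$. For the second it suffices that the groups $(Q/v\wedge D)^{a-2ie-1,\,b-ie}(U_N)$ vanish for all $i\geq1$. The module $Q/v$ is a finite extension of the $H\{j\}$ with $0\leq j\leq s^3$. By the choice of $e$ we are therefore reduced to groups $(H\wedge D)^{a',b'}(U_N)$ with $a'<0$ and $b'<0$. These vanish by (\ref{les}), which proves the claim.

Now choose $N'$ such that restriction from $U_{N'}$ to $U_N$ is zero on $(Q[v^{-1}]\wedge D)^{a,b}$. By (\ref{inj}) it is zero on $(\MGL/p\wedge D)^{a,b}$. So $\MGL/p$ is topological.

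The topological towers in the statement consist of finite groups, so there are no $\lim^1$-terms and we may pass to $BG$. Evenness follows from $K^{2b+1,b}(U_N)=0$, which holds by the proof of Lemma \ref{conn} 2.
\end{proof}

\begin{notation}
We put $\Omega^b(BG)\,\widehat\ot\,R=\lim_N(\Omega^b(U_N)\ot R)$, and similarly for $\MU$. The target of (\ref{cyc}) is the degreewise limit of the rings $\MU^*(U_N)\ot_\bL R$. For $R=\ZZ$ the two topological limits are $\MU^*(BG)$ and Totaro's ring $\MU^*(BG)\ot_{\MU^*}\ZZ$ \cite[\S 2]{T1}.
\end{notation}

\begin{theorem}\label{cob}
Let $R=\ZZ$ or $\ZZ_{(p)}$, and assume that $BG$ has the weak Chow K\"unneth property with coefficients in $R$. Then for all $b$
$$\Omega^b(BG)\,\widehat\ot\,R\cong\MU^{2b}(BG)\,\widehat\ot\,R,\qquad\MU^{2b+1}(BG)\,\widehat\ot\,R=0,$$
and the cycle map (\ref{cyc}) is an isomorphism.
\end{theorem}

\begin{proof}
Let $a\in\{2b,2b+1\}$ and consider the map of towers
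$$A_N=\MGL^{a,b}(U_N)\ot R\to B_N=\MU^a(U_N)\ot R.$$
Note that $A_N=0$ if $a$ is odd. We show that this map is a pro-isomorphism, using three facts.

First, $A_N$ and $B_N$ are finitely generated $R$-modules. For $A_N$ this follows from Theorem \ref{kun} and Recollection \ref{tot} 3., because lifts of generators of the Chow groups generate $\Omega^*(U_N)\ot R$ over $\bL\ot R$.

Second, the map is a pro-isomorphism modulo every positive integer $\ell$. We may assume that $\ell$ is a power of a prime that is not invertible in $R$. Then $A_N/\ell=(\MGL/\ell)^{a,b}(U_N)$, and $B_N/\ell$ embeds into $(\MU/\ell)^a(U_N)$. So the claim follows from Theorems \ref{kun} and \ref{fin}.

Third, the map is rationally a pro-isomorphism. Indeed, $\MGL_\bQ$ is a sum of twists of $H\bQ$, of which only finitely many contribute to $A_N$ or $B_N$ for a given $N$. Moreover $\CH^*(BG;\bQ)\cong H^*(BG;\bQ)$ for every $G$ \cite[Theorem 2.14]{T2}.

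Fix $N$ and let $\ell$ be the order of the torsion subgroup of $A_N$. For large $N'$ the image in $A_N$ of $\ker(A_{N'}\to B_{N'})$ consists of torsion elements that are divisible by $\ell$, and so is zero. The same argument, with the torsion subgroup of $\mathrm{coker}(A_N\to B_N)$, shows that the cokernels are pro-zero. This proves the first assertion.

The group $\CH^b(U_N;R)$ is the cokernel of
$$(x_i)_i:\bigoplus_{i\geq1}\Omega^{b+i}(U_N)\ot R\to\Omega^b(U_N)\ot R,$$
and $\MU^*(U_N)\ot_\bL R$ has the analogous presentation. For each $N$ only finitely many summands are nonzero, so the map between the two direct sums is again a pro-isomorphism. Hence
$$\CH^*(U_N;R)\to\MU^*(U_N)\ot_\bL R$$
is a pro-isomorphism in each degree. Its limit is (\ref{cyc}).
\end{proof}

\begin{remark}
Totaro's conjecture localizes at $p$ after taking the limit. This makes no difference in Theorem \ref{cob}. Let $x\in\MU^*(BG)\,\widehat\ot_{\MU^*}\ZZ$ be homogeneous and map to zero in $\MU^*(BG)\,\widehat\ot_{\MU^*}\ZZ_{(p)}$. By \cite[\S 3]{T1} a positive multiple of $x$ is the class of a cycle. By the theorem this cycle is torsion, so $x$ is torsion. The $p$-primary part of $x$ vanishes at every finite stage and hence is zero. Thus the localization of the limit injects into the limit of the localizations, and both are isomorphic to $\CH^*(BG;\ZZ_{(p)})$.
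\end{remark}

\begin{theorem}\label{conv}
For a finite group $G$ the following are equivalent:
\begin{enumerate}
\item $BG$ is mixed Tate with coefficients in $\bF_p$.
\item $K(n)^*(BG)$ is even for all $n\geq1$, and the cycle map (\ref{cyc}) of $G\times G$ is bijective for $R=\bF_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume 1. Evenness follows from Theorem \ref{fin}. By Theorem \ref{kun} the space $BG$ has the Chow K\"unneth property with coefficients in $\ZZ_{(p)}$, and hence so does $B(G\times G)$. Now reduce the last pro-isomorphism in the proof of Theorem \ref{cob} modulo $p$.

Assume 2.\ and write $P(G)$ for the target of the mod $p$ cycle map. As $G$ is a retract of $G\times G$, its cycle map is bijective too. In each degree $P(G\times G)$ is profinite. It is also countable, because mod $p$ Chow groups do not change from $\overline\bQ$ to $\bC$ \cite[Corollary 2.3.3]{Su}. So it is finite in each degree.

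By \cite[\S 1]{RWY}, a space of finite type whose Morava $K$-theories are all even satisfies the completed K\"unneth formula for its square in $p$-complete Brown--Peterson cohomology. So $P(G)\ot P(G)\to P(G\times G)$ has dense image, and by finiteness it is surjective. Thus $G$ is $p$-decomposable, and Theorem \ref{kun} applies.
\end{proof}

\begin{corollary}\label{fail}
Let $G$ be a finite group with a faithful representation $V$. Assume that $K(n)^*(BG)$ is not even for some $n$, or that $\bC(V)^G$ has nonzero unramified cohomology with coefficients in $\bF_p$ in some positive degree. Then $BG$ fails the weak Chow K\"unneth property, and
$$\CH^*(BG)\ot\CH^*(BG)\to\CH^*(B(G\times G))/p$$
is not surjective.
\end{corollary}

\begin{proof}
In the first case $G$ is not $p$-decomposable, by Theorem \ref{fin}. In the second case the failure of the weak Chow K\"unneth property modulo $p$ is \cite[Corollary 3.1]{T3}. In both cases Theorem \ref{kun} gives the rest.
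\end{proof}

The first case applies to the group of unitriangular $4\times4$ matrices over $\bF_3$ \cite{Kr}. The second applies to certain groups of order $2^6$, and of order $p^5$ for every odd $p$ \cite[\S 3]{T3}.

\appendix
\section{Appendix}

In this appendix we prove the two lemmas that are needed for infinite groups. Lemma \ref{norm} is a case of the motivic Becker--Gottlieb splitting, for which see \cite{Le2,JP}. Lemma \ref{approx} is a motivic form of Feshbach's approximation of compact Lie groups by finite subgroups \cite{Fe}.

Let $G\subset\GL_m$ be a closed subgroup, $E=E_N$ and $U=E/G$. For a smooth $U$-scheme $Y$ we write $[Y]\in\SH(U)$ for its suspension spectrum. The left adjoint of the pullback $\SH\to\SH(U)$ sends $F\wedge[Y]$ to $F\wedge Y_+$ for every $F\in\SH$. So it suffices to construct our maps in $\SH(U)$. We use Morel's theorem that $\pi_{0,0}\tu=\ZZ$ over $\bC$, so that elements of this group are detected by Betti realization.

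\begin{lemma}\label{norm}
There is a closed subgroup $G'\subset G$, whose identity component is a torus, such that $M(E/G')\to M(U)$ has a section.
\end{lemma}

\begin{proof}
If $G_1\subset G$ is a Levi subgroup, then $E/G_1\to U$ is a composite of torsors under vector bundles. So we may assume that $G$ is reductive, though possibly disconnected. Let $G'$ be the normalizer of a maximal torus. The topological Euler characteristic of $G/G'$ is $1$.

By equivariant resolution of singularities, $G/G'$ has a smooth projective equivariant compactification whose boundary is a union of smooth $G$-stable divisors meeting transversally. Twisting by $E$ exhibits $Y=E/G'$ as the complement of a relative simple normal crossing divisor in a smooth projective $U$-scheme. By purity and Atiyah duality \cite{Ho2} the object $[Y]$ is dualizable in $\SH(U)$.

The trace of the diagonal of $Y$ is a map $\tu_U\to[Y]$. Its composite with $[Y]\to\tu_U$ is the Euler characteristic $\chi$ of $[Y]$. Symmetric monoidal functors preserve Euler characteristics, so $\chi$ restricts to $1$ at every closed point. By Lemma \ref{nak} its image in $\Omega^0(U)$ is a unit. This gives the section.
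\end{proof}

\begin{lemma}\label{approx}
There is a finite subgroup $\Gamma\subset G$ such that the reduction map $M(U)\to M(U)/p$ lifts to $M(E/\Gamma)/p$.
\end{lemma}

\begin{proof}
By Lemma \ref{norm} we may assume that the identity component of $G$ is a torus $T$. Put $W=G/T$ and $w=|W|$. Some finite subgroup of $G$ maps onto $W$ \cite[Lemme 5.11]{BoS}, and its intersection with $T$ lies in the $d$-torsion $T[d]$ for some $d$. Dividing $G$ and $E$ by $T[d]$ we may assume that $G=T\rtimes W$.

Let $\mT$ be the torus over $U$ obtained by twisting $T$ with the $W$-torsor $\tilde U=E/T$. Then $E/W$ is a $\mT$-torsor $\xi$, and $E/(T[d]\rtimes W)$ is the torsor $d\xi$ for every $d\geq1$. Multiplication by $w$ factors through a Weil restriction:
$$\mT\to\Res_{\tilde U/U}(\mT_{\tilde U})=\Res_{V/U}\bG_m\to\mT.$$
Here $\pi:V\to U$ is a disjoint union of $\dim T$ copies of $\tilde U$. The torsor induced by $\xi$ under the first map is $\Res_{V/U}(\mL^\times)$ for a line bundle $\mL$ on $V$. Put
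$$Y_j=\Res_{V/U}\big((\mL^{\ot p^j})^\times\big).$$
Then $Y_j$ maps over $U$ to $wp^j\xi=E/(T[wp^j]\rtimes W)$. So it suffices to lift the unit $\tu_U\to\MGL/p$ to $\MGL/p\wedge[Y_j]$ for some $j$. As $\tu_U$ is compact, it is enough to prove that
\begin{equation}\label{col}
\colim_j\ \MGL/p\wedge[Y_j]\to\MGL/p
\end{equation}
is an equivalence in $\SH(U)$, where the colimit is taken along the $p$-th power maps.

This can be checked Zariski locally on $U$. Since $\pi$ is finite, we may therefore assume that $\mL$ is trivial. We use the norm functor $\pi_\ot:\SH(V)\to\SH(U)$ of Bachmann--Hoyois \cite{BH}. It is symmetric monoidal, commutes with base change and extends Weil restriction. Thus $[Y_j]=\pi_\ot(\tu\oplus S^{1,1})$, and the transition map is $\pi_\ot(1\oplus p)$.

Let $c_i:U^{(i)}\to U$ be the finite \'etale scheme of $i$-element subsets of the fibers of $\pi$, and let $\pi_i:V^{(i)}\to U^{(i)}$ be the universal subset. The distributivity law for norms \cite[\S 5]{BH} gives a natural decomposition
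$$\pi_\ot(\tu\oplus S^{1,1})\simeq\bigoplus_{i\geq0}c_{i\sharp}\,\pi_{i\ot}(S^{1,1}).$$
The summand for $i=0$ maps isomorphically to $\tu_U$. On the $i$-th summand the transition map is induced by multiplication with the endomorphism $\pi_{i\ot}(p)$ of $\tu_{U^{(i)}}$.

This endomorphism restricts to $p^i$ at every closed point. By Lemma \ref{nak} its image in $\Omega^0(U^{(i)})$ is $p^i$ plus a nilpotent element. So for $i>0$ some power of it is divisible by $p$, and acts by a null map after smashing with $\MGL/p$. Hence the summands with $i>0$ vanish in the colimit, and (\ref{col}) is an equivalence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} T. Bachmann and M. Hoyois. Norms in motivic homotopy theory. \emph{Ast\'erisque} 425, 2021.

\bibitem{BS} S. Bloch and V. Srinivas. Remarks on correspondences and algebraic cycles. \emph{Amer. J. Math.} 105, 1983.

\bibitem{BoS} A. Borel and J.-P. Serre. Th\'eor\`emes de finitude en cohomologie galoisienne. \emph{Comment. Math. Helv.} 39, 1964.

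\bibitem{De} D. Deshpande. Algebraic cobordism of classifying spaces. arXiv:0907.4437.

\bibitem{Fe} M. Feshbach. The Segal conjecture for compact Lie groups. \emph{Topology} 26, 1987.

\bibitem{GS} J. P. C. Greenlees and H. Sadofsky. The Tate spectrum of $v_n$-periodic complex oriented theories. \emph{Math. Z.} 222, 1996.

\bibitem{He} H. Heine. A topological model for cellular motivic spectra. arXiv:1712.00521.

\bibitem{Ho1} M. Hoyois. From algebraic cobordism to motivic cohomology. \emph{J. Reine Angew. Math.} 702, 2015.

\bibitem{Ho2} M. Hoyois. The six operations in equivariant motivic homotopy theory. \emph{Adv. Math.} 305, 2017.

\bibitem{JP} R. Joshua and P. Pelaez. Additivity of the motivic trace and the motivic Euler-characteristic. \emph{Adv. Math.} 429, 2023.

\bibitem{Kr} I. Kriz. Morava $K$-theory of classifying spaces: some calculations. \emph{Topology} 36, 1997.

\bibitem{Le1} M. Levine. Comparison of cobordism theories. \emph{J. Algebra} 322, 2009.

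\bibitem{Le2} M. Levine. Motivic Euler characteristics and Witt-valued characteristic classes. \emph{Nagoya Math. J.} 236, 2019.

\bibitem{LM} M. Levine and F. Morel. \emph{Algebraic cobordism}. Springer, 2007.

\bibitem{Mo} F. Morel. The stable $\mathbb{A}^1$-connectivity theorems. \emph{K-Theory} 35, 2005.

\bibitem{Pa} T. P\u{a}durariu. Groups of order $p^3$ are mixed Tate. arXiv:1503.04235.

\bibitem{RWY} D. C. Ravenel, W. S. Wilson and N. Yagita. Brown--Peterson cohomology from Morava $K$-theory. \emph{K-Theory} 15, 1998.

\bibitem{Ri} J. Riou. Dualit\'e de Spanier--Whitehead en g\'eom\'etrie alg\'ebrique. \emph{C. R. Math. Acad. Sci. Paris} 340, 2005.

\bibitem{RO} O. R\"ondigs and P. A. {\O}stv{\ae}r. Modules over motivic cohomology. \emph{Adv. Math.} 219, 2008.

\bibitem{Se} P. Sechin. Chern classes from Morava $K$-theories to $p^n$-typical oriented theories. arXiv:1805.09050.

\bibitem{Sp} M. Spitzweck. Periodizable motivic ring spectra. arXiv:0907.1510.

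\bibitem{St} N. P. Strickland. $K(n)$-local duality for finite groups and groupoids. \emph{Topology} 39, 2000.

\bibitem{Su} A. Suslin. Algebraic $K$-theory of fields. \emph{Proceedings of the International Congress of Mathematicians}, Berkeley, 1986.

\bibitem{T1} B. Totaro. The Chow ring of a classifying space. \emph{Proc. Sympos. Pure Math.} 67, 1999.

\bibitem{T2} B. Totaro. \emph{Group cohomology and algebraic cycles}. Cambridge University Press, 2014.

\bibitem{T3} B. Totaro. The motive of a classifying space. \emph{Geom. Topol.} 20, 2016.

\bibitem{T4} B. Totaro. Adjoint functors on the derived category of motives. \emph{J. Inst. Math. Jussieu} 17, 2018.

\bibitem{Ya} N. Yagita. Applications of Atiyah--Hirzebruch spectral sequences for motivic cobordism. \emph{Proc. London Math. Soc.} 90, 2005.

\end{thebibliography}

\end{document}
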